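\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcounter{para}[section]
\renewcommand{\thepara}{\thesection.\Alph{para}}
\newcommand{\para}{\par\medskip\noindent\refstepcounter{para}\textbf{\thepara.}\ }
\numberwithin{equation}{section}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theor]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\KK}{\mathbb K}
\newcommand{\G}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\PGL}{\mathbf{PGL}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
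\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Non-archimedean lattices are not K\"ahler groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a lattice in a product of isotropic simple groups over local fields is not a K\"ahler group if one of the fields is non-archimedean, of any characteristic. The proof deforms unbounded non-archimedean representations of K\"ahler groups. It also shows that rigid local systems on compact K\"ahler manifolds are integral, as conjectured by Simpson in the projective case.
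\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Results}

\para
Fundamental groups of connected compact K\"ahler manifolds are called K\"ahler groups; see \cite{ABCKT}. We ask which lattices belong to this class. Let $I$ be a finite set. For $i\in I$ let $k_i$ be a local field and $\G_i$ a connected, almost simple, isotropic $k_i$-group. Put $G=\prod_i\G_i(k_i)$ and $\rk G=\sum_i\rk_{k_i}\G_i$.

\para
Simpson \cite{Si} found obstructions coming from the archimedean factors of $G$. When some $k_i$ is non-archimedean, Klingler \cite[Theorem 1.1]{Kl} proved that an irreducible lattice in $G$ is not K\"ahler, provided that $\rk G=1$ or that $k_i$ has characteristic zero. In higher rank he uses the integrality theorem of Esnault and Groechenig \cite{EG1}. That theorem concerns complex representations, and an irreducible higher rank lattice in positive characteristic has none with infinite image. The question for these lattices, raised in \cite[Remark 0.2 (5)]{BKT}, is left open in \cite{Kl}. We answer it.

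\begin{theor}\label{main}
Suppose that some $k_i$ is non-archimedean, and let $\Gamma\subset G$ be any lattice. Then $\Gamma$ is not a K\"ahler group. More generally, no K\"ahler group surjects onto $\Gamma$ with finitely generated kernel.
\end{theor}

New examples include the cocompact lattices in $\SL_n(\FF_q((u)))$ for $n\geq3$, and the finitely presented groups $\SL_n(\FF_q[u])$ for $n\geq4$.

\begin{rem}
Neither hypothesis can be dropped. Torsion-free cocompact lattices in Hermitian Lie groups are K\"ahler, and every finitely generated group is a quotient of a surface group.
\end{rem}

\para
Theorem \ref{main} follows from superrigidity and from the next result. For a non-archimedean local field $k$, we equip $k(t)$ with the Gauss norm $|\sum a_mt^m|=\max|a_m|$.

\begin{theor}\label{deform}
Let $X$ be a connected compact K\"ahler manifold, $k$ a non-archimedean local field, and $\rho:\pi_1(X)\to\GL_n(k)$ an absolutely irreducible representation with unbounded image. There is a representation
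\[\rho_t:\pi_1(X)\longrightarrow\GL_n(k[t,t^{-1}])\]
which specializes to $\rho$ at $t=1$ and has the following properties.
\begin{itemize}
\item[\rm(a)] If $\det\rho$ is bounded, then $\det\rho_t=\det\rho$.
\item[\rm(b)] On the subfield $F\subset k(t)$ generated by the traces of $\rho_t$, the Gauss norm is non-trivial and has infinite residue field.
\end{itemize}
\end{theor}

By (b), the residue field of $F$ is transcendental over the prime field. Hence some trace depends on $t$, and if $k$ has characteristic $p$ then $F$ has transcendence degree at least $2$ over $\FF_p$.

An irreducible complex representation with determinant of finite order is \emph{rigid} if it is an isolated point, reduced or not, of the moduli space of representations with that determinant. It is \emph{integral} if it is conjugate to a representation over the algebraic integers.

\begin{cor}\label{integral}
Every rigid representation of a K\"ahler group is integral.
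\end{cor}

For projective manifolds this is Simpson's integrality conjecture \cite{Si}. It was known in rank two \cite{Si} and for reduced isolated points \cite{EG1}; see \cite{KP,dJE,EG2} for extensions of the latter result. Non-reduced isolated points exist \cite{dJEG}. Together with \cite[Theorem 1.3]{LS}, the corollary shows that every rigid $\SL_3(\CC)$-local system on a projective manifold is of geometric origin.

\para
Here is the idea of the proof. The Gromov--Schoen harmonic map \cite{GS} attached to $\rho$ has a spectral variety $L\subset T^*X$, as in \cite{Ka,Ey}. The real part of the tautological form on $L$ governs the growth of flat sections. We perturb its imaginary part to the differential of a map $y$ from $L$ to a circle. We then show that the local system has a continuous grading by the values of $y$. Twisting this grading by a rank one local system on the circle gives $\rho_t$.

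On curves, the grading is akin to the abelianization of Gaiotto, Moore and Neitzke \cite{GMN}, which was related to buildings in \cite{KNPS} and studied over Novikov fields in \cite{Ku}. The expectation that the twist is unobstructed in higher dimension comes from the work of Solomon and Verbitsky on holomorphic Lagrangians \cite{SV}. Section \ref{local} adapts the passage from Stokes filtrations to Stokes gradings \cite{Bo} and the rotation of irregular values \cite{Mo}.

\para
We do not treat non-compact varieties, nor lattices in exotic buildings, which need not have linear representations with infinite image.

\section{Reminder on lattices and harmonic norms}

\para
We use arithmeticity and superrigidity in the following form; see \cite[Theorem IX.1.11 and Chapter VIII, Theorem C]{Ma} and \cite{Ve}.

\begin{theor}[Margulis, Venkataramana]\label{margulis}
Suppose that the $\G_i$ are adjoint and absolutely simple, that $\rk G\geq2$, and that $\Gamma\subset G$ is a finitely generated irreducible lattice.
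\begin{itemize}
\item[\rm(a)] A finite index subgroup of $\Gamma$ is isomorphic to an $S$-arithmetic subgroup $\Lambda\subset\bH(K)$. Here $K$ is a global field, $\bH$ is simply connected and absolutely almost simple, $S$ is finite, and $\sum_{v\in S}\rk_{K_v}\bH\geq2$. If some $k_i$ is non-archimedean, then $\bH$ is isotropic at some non-archimedean $v\in S$.
\item[\rm(b)] Let $\Lambda$ be any such $S$-arithmetic group, and $\bH'$ an adjoint simple group over an algebraically closed field $\Omega$. Every homomorphism $\Lambda\to\bH'(\Omega)$ with Zariski-dense image is induced by an embedding $\sigma:K\to\Omega$ and an algebraic epimorphism ${}^\sigma\bH\to\bH'$.
\end{itemize}
\end{theor}

\para
Let $k$ be a non-archimedean local field or a trivially valued field, with residue field $\kappa$. We write ultrametric norms on finite-dimensional $k$-vector spaces additively, $\nu=\log\|\cdot\|$, and use the distance $\sup|\nu-\nu'|$. A direct sum is \emph{orthogonal} if $\nu(\sum v_a)=\max\nu(v_a)$, that is, if its projectors have operator norm $\leq0$. Any two norms have a common orthogonal basis. The induced norms on homomorphisms, exterior powers and scalar extensions are again denoted by $\nu$.

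A closed subset of a complex manifold of dimension $m$ is \emph{negligible} if its $(2m-1)$-dimensional Hausdorff measure is zero. Such a set is missed by almost every real line of a given direction in a chart, and it disconnects no connected open set. It is removable for bounded holomorphic functions and for Lipschitz subharmonic functions.

Let $V$ be a local system of rank $n$ over $k$ on a connected complex manifold $X$. A \emph{harmonic norm} on $V$ is a locally Lipschitz family of norms $\nu_z$ on its stalks with the following property. Outside a negligible set, $V$ locally has a flat frame $e_1,\dots,e_n$, orthogonal at every point, such that
\[\nu(e_j)=\re f_j\qquad\text{with $f_j$ holomorphic.}\]
We call such points and frames \emph{regular}, and we call the $f_j$ the \emph{exponents}.

\begin{theor}[Gromov--Schoen]\label{gs}
An irreducible local system over a non-archimedean local field on a compact K\"ahler manifold has a harmonic norm.
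\end{theor}

Indeed, the space of norms is the product of $\RR$ and the building of $\PGL_n$, and apartments correspond to bases. The factor $\RR$ is handled by a harmonic $1$-form. In the building no point at infinity is fixed, so there is an equivariant Lipschitz harmonic map \cite[\S7]{GS}, \cite{KS}. Off a closed set of Hausdorff codimension at least two, it locally takes values in an apartment and is pluriharmonic \cite[Theorem 6.4 and \S7]{GS}; see also \cite{DM}.

Harmonic norms pull back under generically finite surjections. Over a trivially valued field, orthogonal direct summands of a harmonic norm are harmonic. To see this, note that in a regular frame the germs of endomorphisms of norm $\leq0$ are the matrices with $A_{ij}=0$ unless $\re f_i\leq\re f_j$ as germs. By the Krull--Schmidt theorem, every complete system of orthogonal idempotents of this algebra is conjugate in it to a diagonal one.

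\para\label{spectral}
The multiset of the $\nu_z(e_j)$ modulo $\log|k^*|$ depends only on $\nu_z$. So the multiset of forms $df_j$ is independent of the regular frame. Its symmetric functions are locally bounded, hence extend to $X$. They define the \emph{spectral variety} $L\subset T^*X$. The projection $\pi:L\to X$ is finite and open, and is a covering off a proper analytic subset. Let $\mu:Y\to X$ be a resolution of its Galois closure. The $n$ sheets, repeated according to multiplicity, give maps $s_j:Y\to L$ and closed holomorphic forms $\theta_j$ on $Y$.

For $x\in X$ there is a unique germ along $L_x=\pi^{-1}(x)$ of a continuous function $\varphi_x$ on $L$ which vanishes on $L_x$ and is a primitive of $df_j$ on each sheet. Indeed, $\theta_j$ vanishes along the fibres of $\mu$, so it has a primitive $\varphi_j$ near $\mu^{-1}(x)$ which vanishes on that fibre. The function $\varphi_i(z)-\varphi_j(z')$ has zero differential on the smooth locus of the analytic set $\{s_i(z)=s_j(z')\}$, hence is locally constant on this set. By properness it vanishes on the part of the set lying over a neighbourhood of $x$.

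\para\label{cone}
A \emph{conical germ} at $x$ is a vector space $E$ over a trivially valued field, together with a germ of harmonic norm on the constant local system $E$ such that $\nu_x=0$ on $E\setminus\{0\}$. We normalize its exponents $f_j$ to be the branches of $\varphi_x$. Then the values of $\nu_z$ on an orthogonal basis are exactly the $\re f_j(z)$. Indeed, the additive constants that could intervene form a locally constant multiset on the regular part of $Y$, and they tend to $0$ as $z\to x$.

Any harmonic norm gives rise to conical germs. Put
\[\gr_xV=\bigoplus_{s\in\RR}E_s,\qquad E_s=\{\nu_x\leq s\}/\{\nu_x<s\}.\]
This is a free graded module of rank $n$ over $\gr k$. For a local field with uniformizer $\varpi$ we have $\gr k=\kappa[\varpi^{\pm1}]$. Choose $\eps_x>0$ such that distinct values of $\nu_x$ on $\End V$ differ by more than $2\eps_x$. Choose a ball $B_x$ around $x$ on which $|\nu_z-\nu_x|<\eps_x$, for both $V$ and $\End V$. For $z\in B_x$, the formula
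\begin{equation}\label{link}
\nu_z(v)=s+\bar\nu_z(\bar v)\qquad\text{when }\nu_x(v)=s
\end{equation}
defines a norm $\bar\nu_z$ on $E_s$ over the trivially valued field $\kappa$. Since $\nu_x$ is obtained from $\nu_z$ by rounding, a basis that is orthogonal for $\nu_z$ is orthogonal for $\nu_x$. So regular frames descend, and each $E_s$ is a conical germ. This construction commutes with $\End$. For $A\in\End V$ and $z\in B_x$ we have
\begin{equation}\label{gap}
\nu_z(A)\leq0\ \Longrightarrow\ \nu_x(A)\leq0,\qquad\qquad
\nu_x(A)<0\ \Longrightarrow\ \nu_z(A)<-\eps_x.
\end{equation}

\section{Gradings near a point}\label{local}

\para
Let $E$ be a conical germ at $x$. An exponent has \emph{type} $\xi\in L_x$ if its differential lies in the part of $L$ near $\xi$. The next lemma is a form of the local product structure of \cite[\S6]{GS}.

\begin{lem}\label{types}
There is a unique decomposition $E=\bigoplus_{\xi\in L_x}E_\xi$, orthogonal near $x$, such that all exponents of $E_\xi$ have type $\xi$.
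\end{lem}

\begin{proof}
Take coordinates centred at $x$ and a real vector $v$ such that the numbers $\lambda_\xi=\re\xi(v)$ are distinct. Order the types by these numbers, and fix $\eta>0$ less than a tenth of their gaps. Consider a box $\{\tau v+w:|\tau|\leq\eps,\ w\in D\}$, where $D$ is a ball in a real hyperplane transverse to $v$. Choosing first $\eps$ and then $D$ small, we arrange that $|\partial_v\re f_j-\lambda_\xi|<\eta$ on the box for exponents of type $\xi$, and that $|f_j|<\eta\eps$ over $D$. On the face $\tau=\pm\eps$, the value $\re f_j$ is then within $2\eta\eps$ of $\pm\eps\lambda_\xi$. Hence the subspaces
\[E_\xi^\pm=\{e\in E:\ \nu_{\pm\eps v+w}(e)<(\pm\lambda_\xi+3\eta)\eps\}\]
do not depend on $w$. The dimensions of $E_\xi^+$ and $E^-_\xi$ are the numbers of exponents of type $\leq\xi$ and $\geq\xi$ respectively. So the dimension of $E_\xi:=E^+_\xi\cap E^-_\xi$ is at least the number of exponents of type $\xi$. Any decomposition as in the statement must be given by this formula.

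Almost every segment $w=\text{const}$ consists of regular points. Along it, for $e\neq0$, the function $\nu(e)$ is locally a maximum of some of the $\re f_j$. At a corner its slope can only increase, so the type of the dominant exponent is non-decreasing. For $e\in E_\xi$ this type starts $\geq\xi$ and ends $\leq\xi$, so it is always $\xi$. Non-zero vectors in different $E_\xi$ therefore have equal norms at no more than one point of the segment. By continuity, the sum of the $E_\xi$ is direct and orthogonal on the whole box. It equals $E$ by dimension.
\end{proof}

\para
A \emph{continuous grading} of a local system $V$, by $\RR$ or by a circle, is a family of decompositions $V_z=\bigoplus_cV_{z,c}$ with the following property. For every degree $c$ occurring at $z$ and every small $\eps>0$,
\[V_{z,c}=\bigoplus_{|c'-c|<\eps}V_{z',c'}\qquad\text{for all $z'$ near $z$}.\]
A continuous $\RR$-grading of a conical germ is \emph{adapted} if at each point $z$ there is an orthogonal basis of homogeneous vectors $e_j$ with
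\[\nu_z(e_j)+i\deg_z(e_j)=f_j(z).\]

\begin{prop}\label{adapted}
A conical germ has a unique germ of adapted grading.
\end{prop}

By uniqueness, this grading and the decomposition of Lemma \ref{types} are compatible with isomorphisms and with orthogonal direct sums. The proof takes the rest of this section.

\para
We first reduce to a statement about circles. An adapted grading given outside a proper analytic subset extends uniquely across it. Indeed, near a point $z$, group the degrees according to their limits $\im f_j(z)$. The resulting coarser decomposition is locally constant on the complement of the subset, hence constant. Take it as the grading at $z$; it is adapted by continuity of $\nu$.

Modify $Y$ so that the non-zero differences $g_{ij}=f_i-f_j$ together define a normal crossing divisor. From now on $j$ indexes the \emph{distinct} exponents. On a small polydisc $P$ centred at a point of $\mu^{-1}(x)$, each $g_{ij}$ with $i\neq j$ is a unit times a non-constant monomial. Let $P^*$ be the complement of the coordinate hyperplanes. After shrinking $P$,
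\begin{equation}\label{turn}
\frac{d}{d\tau}\arg g_{ij}(e^{i\tau}z)>0\qquad(z\in P^*,\ i\neq j).
\end{equation}
We will show that each circle $O=\{e^{i\tau}z\}\subset P^*$ carries at most one adapted grading, and that one exists on a neighbourhood of $O$.

These statements give a unique adapted grading on $P^*$, hence on $P$, for all sufficiently small $P$. The resulting germs glue to a unique germ along $\mu^{-1}(x)$. Over the locus where $\mu$ is a Galois covering, its translates by deck transformations are adapted. They extend, so they coincide with it. The grading therefore descends to the complement of an analytic subset in a neighbourhood of $x$, and it extends across that subset. Uniqueness on $X$ follows by pulling back.

\para
We prove uniqueness on $O$. Let $e_{z,c}$ and $e'_{z,c}$ be the projectors of two adapted gradings. For a non-zero block $A=e_{z,c}e'_{z,c'}$ put
\[w(A)=\nu_z(A)+i(c-c').\]
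Then $\re w(A)\leq0$. Computing in homogeneous orthogonal bases shows that $w(A)=g_{ij}(z)$ for some $i,j$. Suppose that there are non-zero blocks with $c>c'$. For these, $\arg w(A)\in[\pi/2,\pi)$.

The infimum of this argument is attained. Take a minimizing sequence $A_m$ for which $(z_m,c_m,c'_m)$ converges to $(z,c,c')$ and the pair $(i,j)$ is fixed. Since $g_{ij}(z)\neq0$ and its argument is less than $\pi$, we have $c>c'$. For large $m$, $A_m$ is a block of $A=e_{z,c}e'_{z,c'}$. Hence $\nu_z(A)\geq\lim\nu_{z_m}(A_m)$, and $A$ realizes the infimum.

For $z'$ near $z$, the map $A$ is the orthogonal sum of its blocks at $z'$. One of them, say $A'$, has norm $\nu_{z'}(A)$. So $w(A')=g_{ij}(z')$ for a pair with $g_{ij}(z)=w(A)$. If $z'$ lies just before $z$ on $O$, then \eqref{turn} gives $\arg w(A')<\arg w(A)$, a contradiction.

The case $c<c'$ is symmetric, using the largest argument in $(\pi,3\pi/2]$. Thus all blocks with $c\neq c'$ vanish, and the gradings agree.

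\para
We prove existence near $O$. Put $a_j(z,\alpha)=\re(e^{i\alpha}f_j(z))$ for $(z,\alpha)\in P^*\times\RR$. A \emph{splitting} is a decomposition $E=\bigoplus E_j$ in which $\dim E_j$ is the multiplicity of $f_j$. It defines norms
\[\nu_{z,\alpha}\Big(\sum v_j\Big)=\max_{v_j\neq0}a_j(z,\alpha).\]
A family of norms on a subset of $P^*\times\RR$ is \emph{locally split} if it is locally defined by a splitting. The given family on $P^*\times\{0\}$ is locally split. Indeed, the covectors $df_j(z)$ are distinct by \eqref{turn}, so it suffices to apply Lemma \ref{types} to $\gr_zE$ and to lift bases using \eqref{link}. We need two observations.

\smallskip
(i) \emph{If two splittings define the same norms on an open arc of $O\times\{\alpha\}$, they do so on a neighbourhood of that arc in $P^*\times\RR$.}

A non-zero transition block from the $j$-th summand of one splitting to the $i$-th summand of the other forces $a_i\leq a_j$ on the arc. For $i\neq j$ the inequality is strict, because by \eqref{turn} the difference changes sign at each zero. So it persists nearby.

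\smallskip
(ii) \emph{On a compact segment on which each $a_i-a_j$ with $i\neq j$ has at most one zero, a locally split family is defined by a single splitting.}

It suffices to merge two splittings that are valid on adjacent subsegments, at whose common endpoint the $a_j$ are distinct. They split the same flag there. So they are $(E_j)$ and $(gE_j)$, with $g$ in the unipotent radical of the stabilizer of that flag. This radical is the product, in any order, of the groups $1+\Hom(E_j,E_i)$ with $a_i<a_j$ at the endpoint. Each such inequality holds throughout at least one of the two subsegments. So $g=g_0g_1$, where $g_0$ preserves the norms defined by $(E_j)$ on the first subsegment, and $g_1$ preserves them on the second. The splitting $(g_0E_j)$ is valid on both.

\smallskip
Given $\alpha_0$, cut $O$ into arcs on which each $\arg g_{ij}$ varies by less than $\pi$, and at whose endpoints the $a_j(\cdot,\alpha_0)$ are distinct. They remain distinct for $\alpha$ in an open interval $U$ containing $\alpha_0$. Take a locally split family on $O\times\{\alpha\}$, with $\alpha\in U$. By (ii) it is given by one splitting on each arc. Adjacent splittings define the same flag at their common endpoint. They therefore define a locally split family on a neighbourhood of $O\times U$.

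Finitely many intervals $U$ cover $[-\pi/2,\pi/2]$. Starting at $\alpha=0$, and using (i) to glue successive extensions, we extend $\nu$ to a locally split family on $N\times[-\pi/2,\pi/2]$, for some neighbourhood $N$ of $O$. For $z\in N$ set
\[E_{z,c}=\{e\in E:\ \nu_{z,-\pi/2}(e)\leq c,\ \ \nu_{z,\pi/2}(e)\leq-c\}.\]
Each $a_i-a_j$ has at most one zero on $\{z\}\times(-\pi/2,\pi/2)$. Apply (ii) to a compact subsegment containing all these zeros in its interior. The flags do not change beyond it, so one splitting $(E_j)$ defines the norms on all of $\{z\}\times[-\pi/2,\pi/2]$. As $a_j(z,\mp\pi/2)=\pm\im f_j(z)$, we get
\[E_{z,c}=\bigoplus_{\im f_j(z)=c}E_j.\]
This gives the required basis at $z$. Finally, for $\eps$ small and $z'$ near $z$, the sum of the $E_{z',c'}$ with $|c'-c|<\eps$ is
\[\{\nu_{z',-\pi/2}<c+\eps\}\cap\{\nu_{z',\pi/2}<-c+\eps\},\]
which does not depend on $z'$. So the grading is continuous and adapted. This proves Proposition \ref{adapted}.\qed

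\section{A global grading}

In this section $X$ is compact, $k$ is a local field, and $V$ has a harmonic norm.

\para
For $J\subset\{1,\dots,n\}$ put $\theta_J=\sum_{j\in J}\theta_j$. For a map $y$ from $L$ to a circle, put $y_J=\sum_{j\in J}y\circ s_j$, and write $[y_J]\in H^1(Y,\RR)$ for its class.

\begin{lem}\label{angle}
There are a circle $\TT=\RR/\frac1N\ZZ$ and a continuous map $y:L\to\TT$ with the following properties.
\begin{itemize}
\item[\rm(a)] Near each $\xi\in L_x$ we have $y=\im\varphi_x+\psi_\xi\circ\pi$, where $\psi_\xi$ is a smooth $\TT$-valued function near $x$. We put $dy(\xi)=\im\xi+d\psi_\xi(x)$.
\item[\rm(b)] For distinct $\xi,\zeta\in L_x$, the real covectors $\re(\xi-\zeta)$ and $dy(\xi)-dy(\zeta)$ are linearly independent.
\item[\rm(c)] If $\theta_J\neq0$, then $[\re\theta_J]$ and $[y_J]$ are linearly independent.
\item[\rm(d)] If $\theta_J=0$, then $[y_J]=0$.
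\end{itemize}
\end{lem}

\begin{proof}
The differences of the functions $\im\varphi_x$ are locally constant. They define a class $\omega\in H^1(L,\RR)$ with $s_j^*\omega=[\im\theta_j]$.

The sheaf $\pi^{-1}C^\infty_X$ is acyclic, because $\pi$ is finite and its direct image is a $C^\infty_X$-module. Hence every class in $H^1(L,\RR)$ is represented by a form $\beta$ which is, locally on $L$, the pull-back of a smooth closed form on $X$. By compactness, $\beta(\xi)=\beta(\zeta)$ whenever $\xi$ and $\zeta$ lie in the same fibre and are sufficiently close. So $|\beta(\xi)-\beta(\zeta)|\leq C_\beta|\xi-\zeta|$ on all fibres, for a fixed Hermitian metric.

Fix such representatives for a basis of $H^1(L,\RR)$. The conditions in (d) define a rational subspace containing $\omega$. So there are arbitrarily small combinations $\beta$ of these representatives such that $\omega+[\beta]$ is a rational point of that subspace. Integration gives a map $y$ satisfying (a) and (d).

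For $\beta$ small, (b) holds because $\re(\xi-\zeta)$ and $\im(\xi-\zeta)$ are orthogonal and of equal length. For (c), it suffices that $[\re\theta_J]$ and $[\im\theta_J]$ be independent. This is so because a pluriharmonic function on $Y$ is constant.
\end{proof}

Fix such a map $y$. Applying Lemma \ref{types} to the conical germs $E_s$ of \ref{cone} gives $\gr_xV=\bigoplus_{s,\xi}E_{s,\xi}$.

\begin{prop}\label{global}
The local system $V$ has a continuous $\TT$-grading, orthogonal at every point, such that
\[\gr_xV_{x,c}=\bigoplus_{s,\ y(\xi)=c}E_{s,\xi}.\]
\end{prop}

We construct it by successive approximation. Let $\cA$ be the sheaf of flat endomorphisms of $V$ which have norm $\leq0$ at every point. For a continuous function $h>0$, let $\cA_h\subset\cA$ be the ideal with stalks $\{\nu_z<-h(z)\}$. Let $\Sigma\subset X\times\TT$ be the image of $(\pi,y)$.

A \emph{grading of order $r$} assigns to each $x$ a complete system of orthogonal idempotents $(e_{x,c})_{c\in\Sigma_x}$ in $(\cA/\cA_r)_x$. We require that, for $z$ near $x$, the germ of $e_{x,c}$ at $z$ be the sum of the $e_{z,c'}$ with $c'$ near $c$. Equivalently, it is a ring homomorphism from the direct image of $\ZZ_\Sigma$ to $\cA/\cA_r$.

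\para\label{start}
We first find a grading of some order $\delta>0$. For $z$ in $B_x$, which we shrink if necessary, grade $E_{s,\xi}$ by its adapted grading shifted by $\psi_\xi(z)$. This is a continuous $\TT$-grading of the $\gr k$-module $\gr_xV$, with degrees in $\Sigma_z$. Lift its projectors to $\End V$. By \eqref{link} and \eqref{gap}, we obtain a grading $\Phi_x$ of order $\eps_x$ on $B_x$.

We claim that for $x'\in B_x$, the gradings $\Phi_x$ and $\Phi_{x'}$ agree to some positive order near $x'$. For $z$ near $x'$, the idempotents of $\Phi_x$ at $z$ act on $\gr_{x'}V$ by \eqref{gap}. Again by \eqref{gap}, it suffices to show that they define there the same grading as $\Phi_{x'}$.

Now $\gr_{x'}V$ is the associated graded space of $\gr_xV$ for $\bar\nu_{x'}$. It is thus an orthogonal sum of conical germs $E'$ at $x'$, obtained as follows. Take a summand $E_{s,\xi}$, then its part of adapted degree $b$ at $x'$, then the graded piece of level $a$ of that part for $\bar\nu_{x'}$.

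Homogeneous orthogonal bases at $z$ are orthogonal at $x'$, so they descend to $E'$. They show that the exponents of $E'$ are the $f_j-(a+ib)$, where $f_j$ runs over the exponents of $E_{s,\xi}$ with $f_j(x')=a+ib$. They also show that the $\RR$-grading induced on $E'$, shifted by $-b$, is adapted. By Proposition \ref{adapted}, it is the sum of the adapted gradings of the summands $E'_{\xi'}$. Since $\psi_{\xi'}=\psi_\xi+b$ for each $\xi'$ that occurs, the claim follows.

Cover $X$ by the interiors of finitely many compact balls, each contained in some $B_x$. By the claim and compactness, the corresponding $\Phi_x$ agree on all overlaps to a common order $\delta>0$. They glue to a grading $\Phi$ of order $\delta$. Near every point $x$, it agrees with $\Phi_x$ to some positive order.

\para
Let $r\geq\delta$ and $\cJ=\cA_r/\cA_{r+\delta}$. The idempotents of $\Phi$ act on $\cJ$ on both sides. Hence $\cJ$ is the direct image of a sheaf $\widetilde\cJ$ on $\Sigma\times_X\Sigma$, whose stalk at $(x,c,c')$ is $e_{x,c}\cJ_xe_{x,c'}$. Let $Z\subset\Sigma\times_X\Sigma$ be the open set where $c\neq c'$.

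\begin{lem}\label{vanish}
$H^m(Z,\widetilde\cJ)=0$ for all $m$.
\end{lem}

\begin{proof}
For a subquotient bimodule $\cQ$ of $\cJ$ and $d\in\TT$, let $\cQ_d$ be the quotient sheaf of $\cQ$ with stalks $\bigoplus_{c-c'=d}e_{x,c}\cQ_xe_{x,c'}$. The functor $\cQ\mapsto\cQ_d$ is exact. The map $c-c':Z\to\TT\setminus\{0\}$ is proper. By proper base change, it suffices to prove that $H^*(X,\cJ_d)=0$ for each fixed $d\neq0$.

Around each $x$ choose a closed coordinate ball $B\subset B_x$ on which $\Phi$ and $\Phi_x$ agree to some order $\eps_B>0$. For $\xi,\zeta\in L_x$, let $\xi',\zeta'$ denote arbitrary points of $L$ near $\xi,\zeta$ lying over a common point of $B$. We take $B$ so small that the following holds for every pair $(\xi,\zeta)$.
\begin{itemize}
\item[--] If $y(\xi)-y(\zeta)\neq d$, then $y(\xi')-y(\zeta')\neq d$.
\item[--] If $y(\xi)-y(\zeta)=d$, then $y(\xi')-y(\zeta')$ stays in a short arc around $d$, and there are constant real vector fields $v_+,v_-$ on $B$ with
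\begin{equation}\label{fields}
\re(\xi'-\zeta')(v_\pm)>1,\qquad\pm\big(dy(\xi')-dy(\zeta')\big)(v_\pm)<0.
\end{equation}
\end{itemize}
The second condition can be met by Lemma \ref{angle}(b), because $d\neq0$ forces $\xi\neq\zeta$.

Take a smooth partition of unity $\chi_1,\dots,\chi_l$ subordinate to the interiors of finitely many of these balls. For a large integer $M$, interpolate between $r$ and $r+\delta$ by the functions
\[h=r+\frac\delta M(m+\chi_1+\dots+\chi_a),\qquad0\leq m<M,\quad0\leq a\leq l.\]
Choose $M$ so that $\delta/M<\eps_B$ and $|dh(v_\pm)|<1$, for all the chosen balls and vector fields. Consecutive functions $h\leq h'$ differ only on a compact subset of the interior of one ball $B$, with centre $x$ say. It suffices to show that $(\cA_h/\cA_{h'})_d$ has no cohomology on $B$.

As $h'-h<\eps_B$, the action of $\Phi$ on $\cA_h/\cA_{h'}$ is that of $\Phi_x$. Filter this sheaf by $\nu_x$. The filtration is finite, and by \eqref{gap} it is stable under $\cA$. By \eqref{link}, its graded pieces are direct sums of sheaves $\cQ=\cW_h/\cW_{h'}$ of the following form. Here $W=\Hom(E_{s_1,\zeta},E_{s_1+s,\xi})$, and $\cW_h$ is the subsheaf of the constant sheaf $W$ with stalks
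\[\{w\in W:\ s+\bar\nu_z(w)+h(z)<0\}.\]
The space $W$ has a continuous orthogonal grading whose degrees are among the $y(\xi')-y(\zeta')$, and $\cQ_d$ is the part of $\cQ$ of degree $d$. It is zero unless $y(\xi)-y(\zeta)=d$.

In the latter case, let $\cW^+$ and $\cW^-$ be the subsheaves of $W$ whose stalks are the sums of the parts of degree $>d$ and $<d$ respectively. Put $\cQ^\pm=(\cW_h\cap\cW^\pm)/(\cW_{h'}\cap\cW^\pm)$. Orthogonality gives an exact sequence
\[0\longrightarrow\cQ^+\oplus\cQ^-\longrightarrow\cQ\longrightarrow\cQ_d\longrightarrow0.\]
Fix $w\neq0$ in $W$. The function $\bar\nu_z(w)$ is a continuous selection among the differences $\re\varphi_x(\xi')-\re\varphi_x(\zeta')$. Likewise, the lowest and the highest degree of $w$ are continuous selections among the $y(\xi')-y(\zeta')$. By \eqref{fields}, the functions $\bar\nu(w)+h$ and $\bar\nu(w)+h'$ are non-decreasing along $v_\pm$. The lowest degree is non-increasing along $v_+$, and the highest degree is non-decreasing along $v_-$. These statements are clear on lines avoiding the branch locus, and they follow on all lines by continuity.

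Thus each of $\cQ,\cQ^+,\cQ^-$ has the form $\cS/\cS'$, where $\cS'\subset\cS\subset W$ agree near $\partial B$ and have non-increasing stalks along a constant vector field. On a chord $[0,1]$ of $B$ in that direction, such a subsheaf is a direct sum of constant sheaves and of extensions by zero $\kappa_{[0,\tau)}$. The latter have no cohomology, so $R\Gamma([0,1],\cS)$ is the stalk of $\cS$ at $1$. The same holds for $\cS'$. Hence $\cS/\cS'$ has no cohomology on any of these chords, and by proper base change it has none on $B$. The exact sequence now gives the result for $\cQ_d$.
\end{proof}

\para
We show that a grading of order $r\geq\delta$ which lifts $\Phi$ can be lifted to order $r+\delta$. Since $\cJ^2=0$, its idempotents at a given point $x$ lift to a complete orthogonal system in $(\cA/\cA_{r+\delta})_x$. Two lifts $e,e'$ are conjugate by $1+\sum_{c\neq c'}a_{cc'}$ for unique elements $a_{cc'}\in\widetilde\cJ_{(x,c,c')}$, namely
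\begin{equation}\label{diff}
a_{cc'}=e_ce'_{c'}.
\end{equation}
Let $\cP_{(x,c,c')}$ be the set of lifts at $x$ modulo the relation $a_{cc'}=0$. It is a torsor under $\widetilde\cJ_{(x,c,c')}$. The set of lifts at $x$ is the product of these torsors over all $c\neq c'$.

A lift $e$ at $x$ extends to a complete orthogonal system near $x$. At a nearby point $z$ it can be refined to a lift at $z$, by lifting idempotents inside each corner $e_c(\cA/\cA_{r+\delta})_ze_c$. Two such refinements have $a_{c_1c_1'}=0$ whenever $c_1,c_1'$ are near distinct points $c,c'$ of $\Sigma_x$. So $e$ determines a section of $\cP$ near $(x,c,c')$. By \eqref{diff}, the sections determined by $e$ and $e'$ differ by the germ $a_{cc'}$. Sections coming from different points are compatible, since a refinement of a refinement is a refinement. Thus $\cP$ is a $\widetilde\cJ$-torsor on $Z$.

By Lemma \ref{vanish}, $\cP$ has a global section. This section gives a lift at each point of $X$. For $z$ near $x$, the lift at $z$ differs from a refinement of the lift at $x$ only by blocks $a_{c_1c_1'}$ with $c_1,c_1'$ near the same point of $\Sigma_x$. It is therefore itself such a refinement. We have obtained a grading of order $r+\delta$.

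\para
Iterating gives compatible gradings of all orders $m\delta$. As $k$ is complete, their idempotents converge at each point $x$ to a complete orthogonal system $(e_{x,c})$ in $\End V_x$, of norm $\leq0$.

It remains to check continuity. Let $U$ be a small ball around $x$ on which $|\nu_z-\nu_x|<1$ for $\End V$, and over which $\Sigma$ separates into clusters around the points of $\Sigma_x$. For every $m$, the sum of the $e_{z,c'}$ over one cluster is locally constant on $U$ modulo the subgroup $\{\nu_x<1-m\delta\}$. So this sum is constant. Finally, $e_{x,c}$ has the same image in $\End(\gr_xV)$ as the corresponding idempotent of $\Phi_x$. This proves Proposition \ref{global}.\qed

\section{Proof of Theorem \ref{deform}}

\para
Let $V$ be the local system of $\rho$. Give it a harmonic norm by Theorem \ref{gs}, and a grading by Proposition \ref{global}. Let $\cL$ be the local system of free $k[t^{\pm1}]$-modules of rank one on $\TT$ with monodromy $t$. Set
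\[(V_t)_x=\bigoplus_cV_{x,c}\otimes_k\cL_c.\]
Continuity of the grading and parallel transport along short arcs of $\TT$ make $V_t$ a local system. Its monodromy $\rho_t$ specializes to $\rho$ at $t=1$.

We have $\det V_t=\det V\otimes b^*\cL$, where $b(x)=\sum_c(\dim V_{x,c})\,c$, so that $b\circ\mu=y_{\{1,\dots,n\}}$. If $\det\rho$ is bounded, then $\sum_j\re\theta_j$ is exact, so $\sum_j\theta_j=0$. Lemma \ref{angle}(d) then shows that $b$ is null-homotopic, since $\pi_1(Y)$ has image of finite index in $\pi_1(X)$. This proves (a).

Let $\KK$ be the completion of $k(t)$. Since $|t|=1$, the local system $V_t\otimes\KK$ has a family of norms for which it is locally isometric to $V\otimes\KK$.

\para
An unbounded absolutely irreducible representation has a trace of absolute value $>1$. The Gauss norm of a Laurent polynomial is at least its absolute value at $t=1$. So the Gauss norm is non-trivial on $F$, and it is discrete.

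Suppose that its residue field is finite. Being absolutely irreducible, $\rho_t$ is conjugate over a finite extension $\KK'$ of $\KK$ to a representation over a finite extension $F'\subset\KK'$ of $F$. The closure $k'$ of $F'$ is a local field. We obtain an absolutely irreducible local system $V'$ over $k'$ and an isomorphism
\[A:V'\otimes\KK'\longrightarrow V_t\otimes\KK'.\]
Give $V'$ a harmonic norm. For each $m$, the function $\nu(\bigwedge^mA)$ is Lipschitz on $X$. Off a negligible set it is locally a maximum of pluriharmonic functions. It is therefore subharmonic, hence constant.

Replace $Y$ by a generically finite cover on which the forms $\theta'_j$ of $V'$ are also defined. This preserves Lemma \ref{angle}(c). Let $Y^0\subset Y$ be the preimage of the set of points which are regular for both norms. Its complement is negligible, so $Y^0$ is connected and $\pi_1(Y^0)$ surjects onto $\pi_1(Y)$.

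Consider a flat homomorphism whose norm is at most a constant $C$, written in regular frames over a connected open set. The norm of each non-zero matrix component is pluriharmonic. By the maximum principle, it is either everywhere $<C$ or identically $C$. In the second case the two basis vectors involved have the same form $\theta$.

Apply this to changes of regular frames. It shows that the modules $\gr_zV$ form a local system $M$ on $Y^0$, in which the classes $\bar e_j$ are flat. Moreover $M=\bigoplus_\theta M_\theta$, where $M_\theta$ is spanned by the $\bar e_j$ with $\theta_j=\theta$. The monodromy of $M_\theta$ along a loop $\gamma$ is homogeneous of degree $\int_\gamma\re\theta$. Taking determinants, we see that these periods lie in $\QQ\log|\varpi|$.

For $J\subset\{1,\dots,n\}$, let $M_J$ be the summand $\bigotimes_\theta\bigwedge^{n_\theta}M_\theta$ of $\bigwedge^{|J|}M$, where $n_\theta$ is the number of $j\in J$ with $\theta_j=\theta$. If $\int_\gamma\re\theta_J=0$, then $\gamma$ acts on $M_J$ by a degree-preserving automorphism of a finitely generated graded $\kappa[\varpi^{\pm1}]$-module. This automorphism has finite order, because $\kappa$ is finite. The same holds for the analogous local systems $M'_{J'}$ attached to $V'$. By Proposition \ref{global}, the analogous local system attached to $V_t$ is $M_J\otimes y_J^*\gr\cL$, where $\gr\cL$ has as monodromy the residue $\bar t$ of $t$.

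\para
Suppose that the $(J,J')$ component of $\bigwedge^mA$ has norm $\nu(\bigwedge^mA)$ at some point of $Y^0$. We claim that $\theta_J=0$.

The maximum principle above shows that $\theta_J=\theta'_{J'}$. It also shows that the leading term of $\bigwedge^mA$ induces a non-zero flat map
\[M'_{J'}\longrightarrow M_J\otimes y_J^*\gr\cL,\]
after extension of scalars to $\gr\KK'$. Let $\gamma$ be a loop with $\int_\gamma\re\theta_J=0$. Some power of $\gamma$ acts trivially on both $M'_{J'}$ and $M_J$. Since $\bar t$ is not a root of unity, $y_J$ has winding number zero along $\gamma$. As the periods of $\re\theta_J$ are commensurable, the classes $[y_J]$ and $[\re\theta_J]$ are linearly dependent. The claim now follows from Lemma \ref{angle}(c).

At a point of $Y^0$, apply Gaussian elimination to $A$, always choosing a component of maximal norm as pivot. The elementary operations are isometries, and the norms of the successive pivots are non-increasing. So for each $m$ the minor on the first $m$ pivot rows and columns attains $\nu(\bigwedge^mA)$. If $j_1,\dots,j_n$ are the pivot rows, the claim gives $\theta_{j_1}+\dots+\theta_{j_m}=0$ for every $m$. Hence all the $\theta_j$ vanish. The harmonic norm on $V$ is then locally constant, so $\rho$ is bounded. This contradiction proves (b).\qed

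\para
We deduce Corollary \ref{integral}. A rigid representation $\rho$ is conjugate to one defined over a number field $K$. Suppose that it is unbounded at a finite place $v$. Theorem \ref{deform} gives a family over $K_v[t^{\pm1}]$ which passes through $\rho$ and has constant determinant and non-constant character. Then $\rho$ is not isolated in the moduli space over $K_v$. This is impossible, since being isolated is invariant under field extension. So $\rho$ is bounded at every finite place, and it is integral by \cite[Corollaries 2.3 and 2.5]{Ba}.\qed

\section{Proof of Theorem \ref{main}}

\para
Suppose that $\Gamma$ is the quotient of a K\"ahler group by a finitely generated normal subgroup. Then $\Gamma$ is finitely generated. The supposition passes to finite index subgroups, and to quotients by finitely generated normal subgroups. Passing to the adjoint groups and writing them as restrictions of scalars, we may assume that the $\G_i$ are adjoint and absolutely simple.

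If $\Gamma$ is reducible, it has a finite index subgroup $\Gamma_1\times\Gamma_2$, where $\Gamma_1,\Gamma_2$ are lattices in complementary subproducts. Both are finitely generated, so we may replace $\Gamma$ by one whose ambient group has a non-archimedean factor. By induction we may assume that $\Gamma$ is irreducible.

If $\rk G=1$, the finitely generated lattice $\Gamma$ is virtually a non-abelian free group \cite{Lu}. But an extension of a group with infinitely many ends by a finitely generated group is never K\"ahler \cite{ABR}, \cite[Chapter 4]{ABCKT}.

\para
Assume now that $\rk G\geq2$. With the notation of Theorem \ref{margulis}(a), there is an exact sequence
\[1\longrightarrow N\longrightarrow\pi_1(X)\longrightarrow\Lambda\longrightarrow1,\]
where $X$ is compact K\"ahler and $N$ is finitely generated. Let $v\in S$ be a non-archimedean place at which $\bH$ is isotropic. The group $\Lambda$ is Zariski-dense in $\bH$ and unbounded in $\bH(K_v)$. Hence it is unbounded in every non-trivial algebraic representation of $\bH$ over a finite extension of $K_v$.

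Let $\tau:\bH\to\SL_n$ be a non-trivial representation of smallest dimension over $\overline K$. It is irreducible, and it is defined over a finite extension $k$ of $K_v$. Apply Theorem \ref{deform} to the resulting representation of $\pi_1(X)$. We get $\rho_t:\pi_1(X)\to\SL_n(k[t^{\pm1}])$.

We claim that $\rho_t$ is trivial on $N$. Suppose first that the image of $N$ in $\PGL_n(k[[t-1]])$ is non-trivial. The first non-trivial term of its expansion is a non-zero equivariant homomorphism $N\to M_n(k)/k$. Its image is a finitely generated $\Lambda$-stable subgroup, so $\Lambda$ preserves an $\mathcal O_k$-lattice in the $k$-span of that image. Therefore $\bH$ acts trivially on the span. But $M_n(k)/k$ has no non-zero invariants, because $\bH$ is perfect and $\tau$ is absolutely irreducible. Thus $\rho_t(N)$ consists of scalars. These are roots of unity, hence independent of $t$, hence equal to $1$.

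\para
So $\rho_t$ is a representation of $\Lambda$. Like its specialization $\tau$, it is absolutely irreducible on every finite index subgroup. Let $\Omega$ be an algebraic closure of $k(t)$. Choose a finite index subgroup $\Lambda'$ whose image has connected Zariski closure in $\SL_n(\Omega)$. This closure is semisimple. We have $\Omega^n=\bigotimes_aU_a$, with one non-trivial irreducible representation $U_a$ for each of its almost simple factors.

By Theorem \ref{margulis}(b), each homomorphism $\Lambda'\to\PGL(U_a)$ comes from an embedding $\sigma_a:K\to\Omega$ and a non-trivial projective representation of ${}^{\sigma_a}\bH$. The latter lifts to a linear representation, because $\bH$ is simply connected. By the choice of $n$ we have $\dim U_a\geq n$, so there is only one factor.

On $\Lambda'$, the representation $\rho_t$ therefore agrees up to roots of unity with an algebraic representation of ${}^\sigma\bH$, for a single embedding $\sigma$. All eigenvalues of elements of $\rho_t(\Lambda)$ are then algebraic over the global field $\sigma(K)$. Hence the trace field $F$ is algebraic over $\QQ$, or has transcendence degree at most one over $\FF_p$. Both possibilities contradict Theorem \ref{deform}(b).\qed

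\begin{thebibliography}{ABCKT}
\small
\bibitem[ABCKT]{ABCKT} J. Amor\'os, M. Burger, K. Corlette, D. Kotschick, D. Toledo, \emph{Fundamental groups of compact K\"ahler manifolds}, Math. Surveys Monogr. 44, AMS, 1996.
\bibitem[ABR]{ABR} D. Arapura, P. Bressler, M. Ramachandran, \emph{On the fundamental group of a compact K\"ahler manifold}, Duke Math. J. 68 (1992).
\bibitem[Ba]{Ba} H. Bass, \emph{Groups of integral representation type}, Pacific J. Math. 86 (1980).
\bibitem[Bo]{Bo} P. Boalch, \emph{Topology of the Stokes phenomenon}, arXiv:1903.12612.
\bibitem[BKT]{BKT} Y. Brunebarbe, B. Klingler, B. Totaro, \emph{Symmetric differentials and the fundamental group}, Duke Math. J. 162 (2013).
\bibitem[DM]{DM} Y. Deng, C. Mese, \emph{Existence and unicity of pluriharmonic maps to Euclidean buildings and applications}, arXiv:2410.07871.
\bibitem[EG1]{EG1} H. Esnault, M. Groechenig, \emph{Cohomologically rigid local systems and integrality}, Selecta Math. 24 (2018).
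\bibitem[EG2]{EG2} H. Esnault, M. Groechenig, \emph{The Grothendieck--Katz conjecture for privileged local systems}, arXiv:2606.16873.
\bibitem[Ey]{Ey} P. Eyssidieux, \emph{Sur la convexit\'e holomorphe des rev\^etements lin\'eaires r\'eductifs d'une vari\'et\'e projective alg\'ebrique complexe}, Invent. Math. 156 (2004).
\bibitem[GMN]{GMN} D. Gaiotto, G. Moore, A. Neitzke, \emph{Spectral networks}, Ann. Henri Poincar\'e 14 (2013).
\bibitem[GS]{GS} M. Gromov, R. Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992).
\bibitem[dJE]{dJE} A. J. de Jong, H. Esnault, \emph{Integrality of the Betti moduli space}, Trans. Amer. Math. Soc. 377 (2024).
\bibitem[dJEG]{dJEG} A. J. de Jong, H. Esnault, M. Groechenig, \emph{Rigid non-cohomologically rigid local systems}, arXiv preprint (2022).
\bibitem[Ka]{Ka} L. Katzarkov, \emph{On the Shafarevich maps}, in Algebraic geometry (Santa Cruz 1995), Proc. Sympos. Pure Math. 62, AMS, 1997.
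\bibitem[KNPS]{KNPS} L. Katzarkov, A. Noll, P. Pandit, C. Simpson, \emph{Harmonic maps to buildings and singular perturbation theory}, Comm. Math. Phys. 336 (2015).
\bibitem[KP]{KP} C. Klevdal, S. Patrikis, \emph{$G$-rigid local systems are integral}, arXiv:2009.07350.
\bibitem[Kl]{Kl} B. Klingler, \emph{$p$-adic lattices are not K\"ahler groups}, \'Epijournal G\'eom. Alg\'ebrique 3 (2019), Article 6.
\bibitem[KS]{KS} N. Korevaar, R. Schoen, \emph{Global existence theorems for harmonic maps to non-locally compact spaces}, Comm. Anal. Geom. 5 (1997).
\bibitem[Ku]{Ku} T. Kuwagaki, \emph{On the generic existence of WKB spectral networks/Stokes graphs}, arXiv:2408.05399.
\bibitem[LS]{LS} A. Langer, C. Simpson, \emph{Rank 3 rigid representations of projective fundamental groups}, Compos. Math. 154 (2018).
\bibitem[Lu]{Lu} A. Lubotzky, \emph{Lattices in rank one Lie groups over local fields}, Geom. Funct. Anal. 1 (1991).
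\bibitem[Ma]{Ma} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.
\bibitem[Mo]{Mo} T. Mochizuki, \emph{Wild harmonic bundles and wild pure twistor $D$-modules}, Ast\'erisque 340 (2011).
\bibitem[Si]{Si} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).
\bibitem[SV]{SV} J. Solomon, M. Verbitsky, \emph{Locality in the Fukaya category of a hyperk\"ahler manifold}, Compos. Math. 155 (2019).
\bibitem[Ve]{Ve} T. N. Venkataramana, \emph{On superrigidity and arithmeticity of lattices in semisimple groups over local fields of arbitrary characteristic}, Invent. Math. 92 (1988).
\end{thebibliography}

\end{document}
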